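\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\nn}{\mathfrak n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Analyticity of branch sets in dimension three]{Branch sets of two-valued harmonic functions in dimension three are analytic almost everywhere}
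\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The differential of a two-valued $C^1$ harmonic function is Dir-minimizing in the sense of Almgren. On three-dimensional domains we prove that:
\begin{itemize}
\item its singular set is a real-analytic curve outside a closed set of length zero;
\item its frequency is locally constant along this curve;
\item the branch points of integer frequency have length zero.
\end{itemize}
The first two properties were known only on an open dense subset of the singular set. The proof combines a Newton scheme for the singular curve with analytic interpolation from a set of positive length.
\end{abstract}

\maketitle

\section*{Introduction}

De Lellis and Spadaro proved that a Dir-minimizing $Q$-valued function of two variables has isolated singularities \cite[Theorem 0.12]{DLS}. In three variables one expects the singular set to be a curve. The purpose of this paper is to prove this, up to a closed null set, for the minimizers that are differentials of two-valued harmonic functions.

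In $m$ variables the singular set has dimension at most $m-2$ \cite{Alm,DLS}. It is rectifiable, and for $Q=2$ it has locally finite measure \cite{KW1,KW2,DMSV}. Krummel and Wickramasekera showed that the tangent function is unique at $\cH^{m-2}$-a.e.\ singular point \cite{KW1,KW2}. For $Q=2$, Krummel proved that the branch set is real-analytic wherever the frequency is locally constant on it, and hence on an open dense subset \cite{Kru}. The parallel theory for $\Z/2$ harmonic spinors and $1$-forms is due to Taubes \cite{Tau}, Zhang \cite{Zh} and Li, Parise and Zhang \cite{LPZ}.

These results leave open the possibility of a Cantor set of positive measure, made of points of high frequency, with branch curves of lower frequency in its gaps. For smooth Riemannian metrics this happens. Chen and He \cite{CH} constructed $\Z/2$ harmonic $1$-forms whose frequency jumps on a Cantor set, and it is reported in \cite{LPZ} that this set can have positive length. Li, Parise and Zhang ask whether the frequency jumping set is null when the ambient data are real-analytic. We give a positive answer for two-valued harmonic functions on Euclidean three-space.

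\subsection*{Two-valued harmonic functions}
We use the notation of \cite{DLS}. A function $v:\Omega\to\mathcal A_2(\R^n)$ is a \emph{two-valued $C^1$ harmonic function} if its $1$-jet is continuous and $v$ is a sum of two harmonic functions near every point at which it is a sum of two $C^1$ functions. The remaining points form the \emph{branch set} $\mathcal B_v$.

These functions are the linear model for branch points of two-valued minimal graphs and of stable minimal hypersurfaces \cite{SW,KW1}. The map $f=Dv$ is Dir-minimizing \cite{St}. We denote its singular set by $\Sigma_f$; it contains $\mathcal B_v$. Frequencies always refer to the average-free part.

\subsection*{The main results}

\begin{theorem}[Regularity of the singular set]\label{t:main}
Let $\Omega\subset\R^3$ be open, let $v:\Omega\to\mathcal A_2(\R^n)$ be a two-valued $C^1$ harmonic function and set $f=Dv$. Then there is a relatively closed set $\Sigma'\subset\Sigma_f$ with $\cH^1(\Sigma')=0$ such that $\Sigma_f\setminus\Sigma'$ is an embedded real-analytic one-dimensional submanifold, on which the frequency of $f$ is locally constant.
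\end{theorem}

\begin{corol}\label{c:main}
The set $\mathcal B_v\setminus\Sigma'$ is an embedded real-analytic one-dimensional submanifold, on which the frequency lies in $\frac12+\Z$. In particular the branch points of integer frequency have length zero.
\end{corol}

An exceptional set is needed, as $v=\pm x_1x_2x_3$ shows. The theorem does not cover general Dir-minimizers, general $\Z/2$ harmonic $1$-forms, or domains of dimension four or more, and we do not show that $\Sigma'$ is countable. The gradient structure is used through the subharmonicity of $|(\cdot-x)\cdot\nabla v-\alpha v|$. The dimension is used through the fact that two points disconnect a curve.

\subsection*{Outline of the proof}
Suppose that $v$ vanishes to order $\alpha$ on a set $E$ of positive length, and that between two density points of $E$ the singular set lies within distance $\sigma$ of an analytic curve. We compare $v$ with a harmonic function branched exactly along this curve. The low order coefficients of the comparison function are analytic along the curve. They are very small on $E$, and therefore very small everywhere. This traps the singular set within distance $\sigma^{1+\gamma}$ of a new analytic curve, and we iterate.

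When $\alpha$ is an integer, thin branch loops act as logarithmic sources, and one coefficient is not analytic to the required accuracy. We then use that the loops have small capacity.

Several tools are classical. They are the three-annulus argument of Simon \cite{Sim}, Kondratiev's expansions \cite{Kon}, Kolmogorov's Newton scheme on shrinking strips, Hermite's interpolation formula and almost holomorphic extensions in the spirit of Dyn'kin \cite{Dyn}. Newton schemes for smooth branch loci appear in \cite{Don}.

Section \ref{s:prelim} collects preliminaries. Section \ref{s:red} reduces the theorem to the improvement step, Proposition \ref{p:improve}. Sections \ref{s:linear} and \ref{s:interp} contain the linear theory and the interpolation lemma. Section \ref{s:proof} proves the improvement step, apart from the logarithmic estimate, which is the subject of Section \ref{s:log}.

\section{Preliminaries}\label{s:prelim}

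This section recalls the results we need and proves two compactness lemmas.

The average of $v$ is harmonic \cite{St}, so we may subtract it. Except in Subsection \ref{ss:main} we assume that $n=1$ and that $v$ is average-free with $Dv\not\equiv0$. Then $v$ is determined by $|v|$, and $\Sigma:=\Sigma_f=\{\nabla v=0\}$. We use the letter $v$ also for a local branch. Outside $\mathcal B_v$, $v$ is a harmonic section of a flat real line bundle, and on $\mathcal B_v$ both $v$ and $\nabla v$ vanish.

A \emph{model of degree} $\alpha\in\{\frac32,2,\frac52,\dots\}$ is a function $\ph=\pm\Re(aw^\alpha)$. Here $a\in\C\setminus\{0\}$ and $w$ is an isometric complex coordinate orthogonal to a line, the \emph{axis}. We use three known facts.
\begin{itemize}
\item[(F1)] Since $Dv$ is Dir-minimizing \cite{St}, Caccioppoli's inequality and \cite[Theorem 3.9]{DLS} give $\alpha_0>0$ such that
$r\sup_{B_r}|\nabla v|+r^{1+\alpha_0}[Dv]_{C^{0,\alpha_0}(B_r)}\le C\sup_{B_{2r}}|v|$.
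\item[(F2)] $\cH^1(\Sigma\cap K)<\infty$ for every compact $K\subset\Omega$ \cite{DMSV}.
\item[(F3)] For $\cH^1$-a.e.\ $x\in\mathcal B_v$ there is a model $\ph_x$, of some degree $\alpha$, such that $r^{-\alpha}v(x+r\,\cdot)\to\ph_x$ in $L^2_{\rm loc}$ as $r\to0$ \cite{KW1,St}. By (F1) the convergence is locally uniform.
\end{itemize}

\begin{lemma}\label{l:close}
Given $\alpha$ and $\eps'>0$, there is $\eps>0$ with the following property. If $\big||v|-|\ph|\big|\le\eps|a|$ on $B_2$ for a model $\ph$ of degree $\alpha$, then $\Sigma\cap B_1\subset\{|w|<\eps'\}$ and the monodromy of $v$ around the axis is $(-1)^{2\alpha}$.
\end{lemma}

\begin{proof}
By (F1), convergence to $\ph$ is $C^1$ convergence on $\overline B_1$, and $\nabla\ph\ne0$ off the axis.
\end{proof}

For a point $x$ and a fixed $\alpha$ we set
\[
R_x(x'):=(x'-x)\cdot\nabla v(x')-\alpha\, v(x').
\]
This is a harmonic section outside $\mathcal B_v$, and it vanishes continuously on $\mathcal B_v$. Hence \emph{$|R_x|$ is subharmonic}. We write $\|\cdot\|_r$ for the $L^2$ mean on $B_r(x)$.

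\begin{lemma}[Decay]\label{l:decay}
There is $\eps_0(\alpha)>0$ with the following property. If $\big|r^{-\alpha}|v(x+r\,\cdot)|-|\ph|\big|\le\eps_0|a|$ on $B_2$ for all $r\le r_0$ and some model $\ph$ of degree $\alpha$, then
\begin{equation}\label{e:decay}
\|R_x\|_{r/2}\le2^{\frac14-\alpha}\|R_x\|_r\qquad\text{for all }r\le r_0.
\end{equation}
\end{lemma}

\begin{proof}
Set $s=\alpha-\frac14$. We claim that, for small $\eps_0$, the inequality $\|R_x\|_{r/2}\ge2^{-s}\|R_x\|_r$ implies $\|R_x\|_{r/4}\ge2^{-s}\|R_x\|_{r/2}$.

If not, after rescaling we find sections $R_k$ with $\|R_k\|_{1/2}=1$, $\|R_k\|_1\le2^s$ and $\|R_k\|_{1/4}\le2^{-s}$. They are locally bounded in $B_1$ by subharmonicity. By Lemma \ref{l:close} a subsequence converges off the axis to a locally bounded harmonic section $R$ with monodromy $(-1)^{2\alpha}$, which satisfies the same three relations. Separation of variables gives $\|R\|_r^2=\sum_d A_dr^{2d}$, with $A_d\ge0$ and $d\in\alpha+\Z$. The three relations force equality in the Cauchy--Schwarz inequality $\|R\|_{1/2}^2\le\|R\|_1\|R\|_{1/4}$. So only one degree occurs, and it equals $s\notin\alpha+\Z$, which is absurd.

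If \eqref{e:decay} failed at some $r$, the claim would give $\|R_x\|_{2^{-k}r}\ge c\,2^{-ks}$ for all $k$, with $c>0$. But $\|R_x\|_r\le Cr^\alpha$ by (F1).
\end{proof}

\section{Reduction to an improvement step}\label{s:red}

We first introduce coordinates in which the region between two singular points becomes an infinite cylinder. We then state the main proposition and derive Theorem \ref{t:main} from it. From now on $\alpha$ is fixed, and constants depend only on $\alpha$.

\subsection{Coordinates}\label{ss:coord}
Write $\R^3=\C\times\R\ni(z,y)$. For a small constant $\eps_1$, define $(\zeta,\tau)\in\C\times\R$ by
\[
y=\tanh(\eps_1\tau),\qquad z=\lambda(\tau)\,\zeta,\qquad\lambda=dy/d\tau,
\]
and set $V=\lambda^{-\alpha}v$. The cylinder $\{|\zeta|\le4\}$ is a thin spindle with tips $(0,\pm1)$. With $b=\lambda'/\lambda=O(\eps_1)$ and $D=\de_\tau-b\,\zeta\cdot\nabla_\zeta$, Laplace's equation for $v$ becomes
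\[
\cL V:=\Delta_\zeta V+\big(D+(\alpha-1)b\big)(D+\alpha b)V=0 .
\]
Let $S_h=\{t\in\C:|\Im t|<h\}$. Consider a curve $\zeta=\Gamma(\tau)\in\R^2$ which extends holomorphically to $S_h$, with $\|\Gamma\|_{C^4(S_h)}\le2\eps_1$. Its slope is $dz/dy=m:=\Gamma'+b\Gamma$. We define the \emph{adapted coordinate} $\xi\in\R^2=\C$ by
\[
\zeta=\Gamma(\tau)+M(\tau)\,\xi,\qquad M=(I+mm^T)^{1/2}.
\]
The choice of $M$ gives
\begin{equation}\label{e:L}
\cL=\Delta_\xi+\cE_1+\cE_2 ,
\end{equation}
where $\cE_1$ lowers the degree of homogeneity in $\xi$ by one and $\cE_2$ preserves it. The coefficients of $\cL$ are polynomial in $\xi$ and holomorphic in $\tau\in S_h$. Together with their first derivatives, they differ from those of $\Delta_\xi+\de_\tau^2$ by $O(\eps_1)$ for $|\xi|\le1$.

For $\tau_0\in\R$, the \emph{frame at $\tau_0$} is obtained by moving the origin of $\R^3$ to the point $\tau_0$ of the curve, dividing lengths by $\lambda(\tau_0)$ and dividing $v$ by $\lambda(\tau_0)^\alpha$. In this frame the linear map $w=M^{-1}(z-my)|_{\tau_0}$ is an isometric coordinate orthogonal to the tangent line. We have $\xi=w$ on the slice $\{\tau=\tau_0\}$. On $B_r$,
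\begin{equation}\label{e:frame}
\xi=w+O(r^2),\qquad\tau=\tau_0+O(r),\qquad v=(1+O(r))\,V .
\end{equation}

\subsection{The improvement step}
The following hypothesis involves two small parameters $q$ and $\vartheta$.

\begin{assumption}\label{a:main}
\begin{itemize}
\item[(a)] $|V|\le2\cdot4^\alpha$ on $\{|\zeta|\le4\}$. The set $\Sigma$ does not meet $\{\frac14\le|\zeta|\le3\}$, and there the monodromy is $(-1)^{2\alpha}$.
\item[(b)] There is a closed set $E\subset\Sigma\cap\{|\zeta|<\frac14\}$ such that \eqref{e:decay} holds at every $x\in E$ with $r_0=\lambda(\tau(x))$.
\item[(c)] $T:=\tau(E)$ contains a closed set $T'$ such that $|T'\cap J|\ge q$ for every interval $J$ of length $2q$, and $|[t-r,t+r]\setminus T|\le\vartheta r$ for all $t\in T'$ and $r\le1$.
\end{itemize}
\end{assumption}

By (a) and interior analyticity, there is an absolute constant $h_0\in(0,\frac14)$ such that the branches of $V$ extend holomorphically, with uniform bounds, to the complex $2h_0$-neighborhood of $\{\frac13\le|\zeta|\le2\}$. We fix $\eps_1\ll h_0$.

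\begin{definition}\label{d:approx}
Let $\frac34h_0\le h\le h_0$. Let $\Gamma$ be a curve with $\|\Gamma\|_{C^4(S_h)}\le\eps_1$, and let $a$ be holomorphic on $S_h$ with $|a-1|\le\frac14$. Given $\gamma>0$, we call $(\Gamma,a)$ a \emph{$\sigma$-approximation} if, for real $\tau$,
\begin{itemize}
\item[(i)] $\Sigma\cap\{|\zeta|\le3\}\subset\{|\xi|<\sigma\}$;
\item[(ii)] $\big||V|-|\Re(a(\tau)\xi^\alpha)|\big|\le\sigma^\gamma\max\{|\xi|,\sigma\}^\alpha$ for $|\xi|\le\sigma^{1-\gamma}$.
\end{itemize}
\end{definition}

We set
\[
L=\log(1/\sigma),\qquad\eta=L^{-1/2},
\]
and we write $A\lesssim B$ when $|A|\le CL^CB$.

\begin{propos}[Improvement]\label{p:improve}
There are positive constants $\gamma,q,\vartheta,\sigma_0,c$ with the following property. Suppose that Assumption \ref{a:main} holds and that $(\Gamma,a)$ is a $\sigma$-approximation on $S_h$, with $\sigma\le\sigma_0$. Then there is a pair $(\Gamma^+,a^+)$, holomorphic on $S_{h-4\eta}$, which satisfies {\rm(i)} and {\rm(ii)} with $\sigma^{1+\gamma}$ in place of $\sigma$. Moreover
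\[
\|\Gamma^+-\Gamma\|_{C^4(S_{h-4\eta})}+\|a^+-a\|_{C^0(S_{h-4\eta})}\le e^{-c\sqrt L},\qquad|\Gamma^+-\Gamma|\lesssim\sigma\ \text{ on }\R .
\]
\end{propos}

\subsection{Proof of Theorem \ref{t:main} and Corollary \ref{c:main}}\label{ss:main}
Call $x\in\Sigma_f$ \emph{good} if near $x$ the set $\Sigma_f$ is an analytic arc on which the frequency is constant. Good points form a relatively open set, so we must show that a.e.\ point is good.

\medskip
\textit{Step 1. Reductions.} For $n>1$, $\Sigma_f$ is the intersection of the singular sets of the nonconstant components, and the frequency is the least of their frequencies. Near a common point, two analytic arcs either coincide or meet only at that point. It therefore suffices to consider $n=1$.

Outside $\mathcal B_v$, $\Sigma$ is locally the critical set of a harmonic function. The sets where this function has a given order or more are analytic, so all but countably many points of $\Sigma\setminus\mathcal B_v$ are good.

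By (F2), (F3) and the theorems of Egorov and Lusin, almost all of $\mathcal B_v$ is covered by countably many compact sets $E$ on which $\alpha$ is constant, $\ph_x$ depends continuously on $x$, and the convergence in (F3) is uniform. By Lemma \ref{l:close}, the chord between two nearby points $x,x'\in E$ is almost parallel to the axis of $\ph_x$. After subdividing $E$, we may assume that it lies in a graph $\cG$ over a line, with Lipschitz constant $\frac1{10}$.

\medskip
\textit{Step 2. Choice of the spindle.} Fix a small $\vartheta'>0$. Call a compact set $K'\subset K\subset\cG$ \emph{interior to $K$} if there is $r_1>0$ such that $\cH^1(\cG\cap B_r(x)\setminus K)\le\vartheta'r$ for all $x\in K'$ and $r\le r_1$. By the density theorem, a.e.\ $x_*\in E$ is a density point of a set $E''$ which is interior to a set $E'$ which is interior to $E$.

Choose $x_-,x_+\in E''$ very close to $x_*$, on opposite sides of it along $\cG$. Apply a similarity sending $x_\pm$ to $(0,\pm1)$. After a rotation about the $y$-axis and multiplication of $v$ by a constant, the models $\ph_{x_\pm}$ tend to $\pm\Re z^\alpha$ as $x_\pm\to x_*$. The convergence in (F3) is uniform at the two tips, so
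\[
\sup_{|\zeta|\le4}\big||V|-|\Re\zeta^\alpha|\big|\to0 ,
\]
and on the part of $E$ between the tips $\zeta\to0$ uniformly.

Lemmas \ref{l:close} and \ref{l:decay} then give (a) and (b) of Assumption \ref{a:main}. They also show that $(0,1)$ is a $\sigma_0$-approximation on $S_{h_0}$. Set $T'=\tau(E')$. An interval of length $2q$ corresponds to an arc of $\cG$ whose length is at least $c\,q\,\eps_1$ times its distance from the nearer tip. Hence (c) holds if $\vartheta'$ is small in terms of $q$, $\vartheta$ and $\eps_1$.

\medskip
\textit{Step 3. Iteration.} Let $\sigma_k=\sigma_0^{(1+\gamma)^k}$ and $L_k=\log(1/\sigma_k)$. The sums $\sum L_k^{-1/2}$ and $\sum e^{-c\sqrt{L_k}}$ tend to zero with $\sigma_0$. If $\sigma_0$ was chosen small, Proposition \ref{p:improve} can thus be iterated indefinitely. It produces $\sigma_k$-approximations $(\Gamma_k,a_k)$ which converge on $S_{3h_0/4}$ to a holomorphic pair $(\Gamma,a)$.

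By (i), $\Sigma\cap\{|\zeta|\le3\}$ is contained in the analytic curve $\Gamma$. The ranges $\sigma_k^{1-\gamma^2/2}\le|\xi|\le\sigma_k^{1-\gamma}$ overlap, and $|\Gamma-\Gamma_k|\le CL_k^C\sigma_k$ on $\R$. So (ii) gives $|V|=|\Re(a\xi^\alpha)|+o(|\xi|^\alpha)$ uniformly, in the coordinate adapted to $\Gamma$. Every point of $\Gamma$ therefore belongs to $\Sigma$, and $f$ has frequency $\alpha-1$ there. Thus $x_*$ is good, which proves the theorem.

Around a good arc the monodromy is $(-1)^{2\alpha}$. If it is trivial, the arc is removable for the bounded harmonic branches of $v$. Otherwise every point of the arc is a branch point. This proves the corollary. \qed

\section{The comparison function}\label{s:linear}

In the rest of the paper we work under the hypotheses of Proposition \ref{p:improve}, with $\sigma$ as small as needed. This section constructs a harmonic section branched exactly along $\Gamma$ and uses it to define $\Gamma^+$.

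We will often use the three lines theorem in the following form. Let $\Phi$ be holomorphic on $S_k$, with $\frac12h_0\le k\le h_0$. If $\Phi\lesssim1$ on $S_k$ and $\Phi\lesssim\sigma^p$ on $\R$, with $p>0$, then
\begin{equation}\label{e:lines}
\Phi',\ \Phi''\lesssim\sigma^p\ \text{ on }\R,\qquad|\Phi|\le e^{-c_p\sqrt L}\ \text{ on }S_{k-\eta}.
\end{equation}
The first estimate follows from Cauchy's formula on discs of radius $1/L$. Note also that, if a function on $\R$ extends holomorphically to $S_k$, then so do its real and imaginary parts, with the same bound.

Let $J=(\alpha+\Z)\cap[0,\alpha]$. Let $\chi=\chi(|\xi|/\sigma)$ be a cutoff which vanishes for $|\xi|\le2\sigma$ and equals $1$ for $|\xi|\ge3\sigma$.

\begin{propos}\label{p:base}
There is a bounded section $G$ on $\{0<|\xi|\le1\}$, with monodromy $(-1)^{2\alpha}$, such that $\cL G=0$ and $G=V$ on $\{|\xi|=1\}$. There are also functions $c_j\lesssim1$, $j\in J$, holomorphic on $S_{h-\eta}$. For real $\tau$ they satisfy:
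\begin{itemize}
\item[(a)] $u:=\chi V-G\lesssim\sigma^\alpha\big(\frac\sigma{\sigma+|\xi|}\big)^\beta$, where $\beta=0$ if $\alpha\in\Z$ and $\beta\in(0,\frac12]$ is a constant otherwise;
\item[(b)] $c_j\lesssim\sigma^{\alpha-j}$, and $G-\sum_{j\in J}\Re(c_j\xi^j)\lesssim(|\xi|+\sigma)^{\alpha+1/2}$ for $|\xi|\le\frac12$;
\item[(c)] $c_\alpha-a\lesssim\sigma^\gamma$, after possibly changing the sign of $V$.
\end{itemize}
If $\alpha\in\Z$, then $\cL G=0$ holds across $\{\xi=0\}$.
\end{propos}

\subsection{Proof of Proposition \ref{p:base}}
\textit{Step 1. Existence and holomorphic dependence.} For $t\in S_h$, replace $\tau$ by $\tau+t$ in the coefficients of $\cL$ and in the boundary data. The resulting operator is close to the Laplacian. By Poincar\'e's inequality it is coercive on $H^1$ sections vanishing on $\{|\xi|=1\}$, also after conjugation with $e^{-|\tau|/10}$.

The Lax--Milgram lemma gives a unique solution $G_t$ in the weighted space. It is holomorphic in $t$, and uniqueness gives $G_{t+s}(\xi,\tau)=G_t(\xi,\tau+s)$ for real $s$. Hence $G=G_0$ extends to a holomorphic function of $\tau\in S_h$ with values in the $H^1$ sections on the unit disc. By Cauchy's formula, any fixed number of its $\tau$-derivatives are $\lesssim1$ on $S_{h-\eta/2}$.

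\medskip
\textit{Step 2. Expansion.} We claim that, on $S_{h-\eta}$ and for $|\xi|\le\frac12$,
\begin{equation}\label{e:exp}
G-\sum_{j\in J}G_j\lesssim|\xi|^{\alpha+1/2},\qquad\Delta_\xi G_j=-\cE_1G_{j-1}-\cE_2G_{j-2}.
\end{equation}
Here $G_j\lesssim1$ is holomorphic in $\tau$, with values in a fixed finite-dimensional space of $j$-homogeneous sections, and $G_j=0$ for $j<0$. We regard $\cL G=0$ as an elliptic equation in $\xi$. All $\tau$-derivatives are estimated by Cauchy's formula, each time shrinking the strip by a small fixed fraction of $\eta$. If $\alpha\in\Z$, then \eqref{e:exp} follows from interior regularity and Taylor's formula.

If $\alpha\notin\Z$, we use linear combinations of the monomials $\xi^{j-i}\bar\xi^{\,i}$ and their conjugates, with $i\in\mathbb N$ and $j\in\frac12+\Z$. This class is preserved by $\cE_1$ and $\cE_2$. Moreover
\[
\Delta\big(\xi^{p+1}\bar\xi^{\,i+1}\big)=4(p+1)(i+1)\,\xi^p\bar\xi^{\,i},
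\]
and $p+1\neq0$ because $p\in\frac12+\Z$.

We measure remainders in the rescaled $H^2$ norm on the annuli $\{|\xi|\sim r\}$. Poincar\'e's inequality for antiperiodic functions and elliptic estimates on these annuli give $G\lesssim1$. Suppose that, for an integer $k\ge0$, the remainder $G-\sum_{j<k}G_j$ is $\lesssim r^k$. By \eqref{e:L}, its $\xi$-Laplacian is an explicit term of degree $k-\frac32$ plus a term $\lesssim r^{k-1}$. We remove the explicit term with the monomials above. Solving mode by mode in the angle, what is left is a harmonic term of degree $k+\frac12$ plus a term $\lesssim r^{k+1}$. There is no resonance, since all angular frequencies lie in $\frac12+\Z$. After $\alpha+\frac12$ steps we obtain \eqref{e:exp}.

We define $c_j$ by letting $\Re(c_j\xi^j)$ be the component of $G_j$ in the angular frequencies $\pm j$.

\medskip
\textit{Step 3. Proof of (a).} By Definition \ref{d:approx} and (F1), $\cL u=\cL(\chi V)$ is supported in $\{|\xi|\le3\sigma\}$ and is bounded by $C\sigma^{\alpha-2}$. Consider
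\[
\Xi=2-|\xi|-\tfrac12\log(\sigma^2+|\xi|^2).
\]
The error terms in $\cL\Xi$ are at most $C\eps_1/|\xi|$ and are absorbed by $\Delta(-|\xi|)=-1/|\xi|$. Hence $\cL\Xi\le-2\sigma^2(\sigma^2+|\xi|^2)^{-2}$.

We compare $|u|$ with $C\sigma^\alpha\Xi$. To handle the axis and the two ends, we add a small multiple of the supersolution $(2-|\xi|-\log|\xi|)\cosh(\eps_1\tau)$. This gives $|u|\le CL\sigma^\alpha$.

Now let $\alpha\notin\Z$ and set $N(r)=\sup_{|\xi|\ge r}|u|$. We claim that $N(r)\le\theta N(r/2)$ for $r\ge6\sigma$, with a constant $\theta<1$. Otherwise we rescale and let $\eps_1\to0$. In the limit we find an antiperiodic harmonic section whose modulus has a positive interior maximum, since $u$ vanishes on $\{|\xi|=1\}$. This contradicts the strong maximum principle. Iterating the claim proves (a).

\medskip
\textit{Step 4. Proof of (b) and (c).} By (a), $G\lesssim\sigma^\alpha$ on $\{\sigma\le|\xi|\le2\sigma\}$. The spaces in \eqref{e:exp} are finite-dimensional and independent. So the coefficients of $G_j$ are $\lesssim\sigma^{\alpha-j}$, and by \eqref{e:lines} the same holds for their first two derivatives. The equation in \eqref{e:exp} then gives $G_j-\Re(c_j\xi^j)\lesssim\sigma^{\alpha-j+1}|\xi|^j$. This proves (b).

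On $\{|\xi|=\sigma^{1-\gamma}\}$, (a) and (b) give $V-\Re(c_\alpha\xi^\alpha)\lesssim\sigma^\gamma|\xi|^\alpha$. Comparing squares with Definition \ref{d:approx}(ii), we get $c_\alpha^2-a^2\lesssim\sigma^\gamma$. Now (c) follows by continuity in $\tau$. \qed

\subsection{The new curve and the local expansion}
By (c) and \eqref{e:lines}, $|c_\alpha-a|\le e^{-c\sqrt L}$ on $S_{h-2\eta}$. We set
\[
a^+=c_\alpha,\qquad\delta=-\frac{c_{\alpha-1}}{\alpha\,c_\alpha},\qquad\Gamma^+=\Gamma+M\delta .
\]
Then $\delta\lesssim1$ on $S_{h-2\eta}$ and $\delta\lesssim\sigma$ on $\R$. Together with \eqref{e:lines} and Cauchy's formula, this gives the bounds on $\Gamma^+-\Gamma$ and $a^+-a$ claimed in Proposition \ref{p:improve}. Fix $\sigma_1=L^K\sigma$, with $K$ a constant such that $|\delta|+3\sigma\le\sigma_1/100$ on $\R$.

For $d\in\C$ we define the recentered coefficients
\[
c_j(\tau;d)=\sum_{i\in J,\ i\ge j}\binom i{i-j}c_i(\tau)\,d^{\,i-j},\qquad b_j(\tau)=c_j(\tau;\delta(\tau)).
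\]
The functions $b_j$ are holomorphic and $\lesssim1$ on $S_{h-2\eta}$, and $b_j\lesssim\sigma^{\alpha-j}$ on $\R$. Note that
\begin{equation}\label{e:center}
c_{\alpha-1}(\tau;d)=\alpha\,c_\alpha(\tau)\,\big(d-\delta(\tau)\big).
\end{equation}

\begin{lemma}[Local expansion]\label{l:local}
Work in the frame at $\tau_0$. Let $|x|\le\sigma_1/10$, $d=w(x)$ and $\sigma_1\le r\le\sqrt\sigma$. Set
\[
\psi=\sum_{j\in J}\Re\big(c_j(\tau_0;d)(w-d)^j\big),\qquad R^\psi=(\cdot-x)\cdot\nabla\psi-\alpha\psi .
\]
Then, on $B_r(x)\cap\{|w-d|\ge\sigma_1/2\}$,
\begin{equation}\label{e:local}
v-\psi-u\lesssim
\begin{cases}
r^{\alpha+1/2}&\text{if }\alpha\in\Z,\\
r^{\alpha+1/2}+\sigma^\alpha(\sigma/|w|)^{1/2}&\text{if }\alpha\notin\Z.
\end{cases}
\end{equation}
On $B_{r/2}(x)$, the mean square root $\big\||R_x|-|R^\psi|\big\|_{r/2}$ is $\lesssim r^{\alpha+1/2}+\sigma^\alpha$. The $L^1$ mean of $\big||R_x|-|R^\psi|\big|$ there is $\lesssim r^{\alpha+1/2}+\sigma^\alpha(\sigma/r)^\beta$.
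\end{lemma}

\begin{proof}
Use Proposition \ref{p:base}(b), \eqref{e:frame} and $c_j'\lesssim\sigma^{\alpha-j}$. On the given region they yield
\[
v-u-\sum_j\Re\big(c_j(\tau_0)w^j\big)\lesssim r^{\alpha+1/2}.
\]
Now expand $w^j$ in powers of $d/(w-d)$. Negative powers of $w-d$ occur only if $\alpha\notin\Z$, and their sum is $\lesssim\sigma^{\alpha+1/2}|w|^{-1/2}$. This proves \eqref{e:local}.

Since $v-\psi$ is harmonic on this region, the gradient estimate gives
\begin{equation}\label{e:Rout}
R_x-R^\psi\lesssim\frac r{|w|}\Big(r^{\alpha+1/2}+\sigma^\alpha\big(\tfrac\sigma{|w|}\big)^\beta\Big)\qquad\text{for }|w-d|\ge\sigma_1 .
\end{equation}
For $|w-d|\le2\sigma_1$, Definition \ref{d:approx}(ii) and (F1) give
\begin{equation}\label{e:Rin}
v,\ \psi\lesssim\sigma^\alpha,\qquad R_x,\ R^\psi\lesssim r\,\sigma^{\alpha-1}.
\end{equation}
It remains to integrate \eqref{e:Rout} and \eqref{e:Rin}.
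\end{proof}

\section{An interpolation lemma}\label{s:interp}

This section shows how to propagate smallness from $T'$ to the whole line, for functions which are holomorphic or nearly so. We center the construction at $\tau=0$; it applies equally at every other point.

Let $h_1=h_0/100$ and $q\le h_1/100$, and set
\[
\nu=\frac{\alpha+1}{\log(h_1/8q)},\qquad N=\lceil\nu L\rceil,\qquad\ell=L^{-3}.
\]
Since $|T'\cap[-q,q]|\ge q$, we can choose points $t_1,\dots,t_N\in T'\cap[-q,q]$ at mutual distance at least $q/N$. We define
\[
P(t)=\prod_{j=1}^N\frac{t-t_j}q,\qquad\omega(\tau)=|P(\tau+iL^{-2})|\quad(\tau\in\R).
\]

\begin{lemma}\label{l:interp}
For small $\sigma$ the following hold.
\begin{itemize}
\item[(a)] $\omega\ge\sigma^{2\nu}$ on $\R$ and $\omega\le\sigma^{-2\nu}$ on $[-q,q]$. For $|t|\ge h_1/4$ we have $|P(t)|\ge\sigma^{-\alpha-1}$. On intervals of length $O(\ell)$, $\omega$ varies by a factor $1+O(1/L)$.
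\item[(b)] Let $\Phi$ be $C^1$ on the disc $\{|t|\le h_1\}$, with $|\bar\de\Phi(t)|\le\Lambda\,\omega(\Re t)/(\ell+|\Im t|)$. Then, for real $|\tau|\le h_1/2$,
\[
\frac{|\Phi(\tau)|}{\omega(\tau)}\le C\max_j\frac{|\Phi(t_j)|}{\omega(t_j)}+C\Lambda(\log L)^2+C\sigma^{\alpha+1}\sup|\Phi| ,
\]
where $C$ does not depend on $q$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\ell_1=L^{-2}$ and $p_j(\tau)=\ell_1/|\tau-t_j+i\ell_1|$. The $k$-th nearest node to any point is at distance at least $(k-1)q/2N$ from it. Hence $\omega\ge\ell_1(2e)^{-N}$. It also follows that the sum of $\ell_1/|t-t_j|$ over all nodes but the nearest tends to zero with $\sigma$. In particular $\sum_jp_j\le2$ and $|\omega'|\le2\omega/\ell_1$. The other bounds in (a) are immediate.

For (b) we use the Cauchy--Pompeiu formula for $\Phi/P$:
\[
\Phi(\tau)=\sum_j\frac{P(\tau)\Phi(t_j)}{P'(t_j)(\tau-t_j)}
+\frac{P(\tau)}{2\pi i}\oint_{|t|=h_1}\frac{\Phi(t)\,dt}{P(t)(t-\tau)}
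-\frac{P(\tau)}\pi\iint\frac{\bar\de\Phi(t)\,dA}{P(t)(t-\tau)} .
\]
We have
\[
\frac{|P(\tau)|}{\omega(\tau)}\le\min\Big\{1,\ \frac{p_j(\tau)|\tau-t_j|}{\ell_1}\Big\},\qquad\omega(t_j)\le2\ell_1|P'(t_j)| .
\]
With (a), these inequalities bound the first two terms as claimed.

For the last term, note that $\omega(\Re t)\le|P(t)|$ when $|\Im t|\ge\ell_1$. In general $\omega(\Re t)\le2|P(t)|\big(1+\sum_j\ell_1/|t-t_j|\big)$. Using $|\tau-t_j|\le|\tau-t|+|t-t_j|$, we obtain
\[
\frac{|P(\tau)|\,\omega(\Re t)}{\omega(\tau)\,|P(t)|\,|t-\tau|}\le\frac C{|t-\tau|}+C\sum_j\frac{p_j(\tau)}{|t-t_j|}.
\]
Finally, the integral of $(\ell+|\Im t|)^{-1}|t-s|^{-1}$ over the disc is at most $C(\log L)^2$ for every real $s$.
\end{proof}

Taking $\Lambda=0$ and using the lemma at every center, we get the following consequence.

\begin{corol}\label{c:remez}
Let $\Phi\lesssim1$ be holomorphic on $S_{h_0/2}$, and let $0<p\le\alpha+1$. If $\Phi\lesssim\sigma^p$ on $T$, then $\Phi\lesssim\sigma^{p-4\nu}$ on $\R$.
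\end{corol}

\section{Proof of the improvement step}\label{s:proof}

We first show that the recentered coefficients of positive degree are small. We then use the subharmonicity of $|R_x|$ to pass to scales below $\sigma$. Set
\[
\kappa=\frac1{2\alpha+1},\qquad\kappa'=\frac\kappa{8\alpha},\qquad\rho=\sigma^{1-\kappa'} .
\]
Constants $\gamma_1\le\kappa'/4$ and $\vartheta$ will be fixed in Section \ref{s:log}, independently of $q$ and $\gamma$. We then fix $q$ so that $4\nu\le\gamma_1/2$.

\begin{lemma}\label{l:small}
\begin{itemize}
\item[(a)] Let $x\in E$ and $\tau_0=\tau(x)$. In the frame at $\tau_0$,
\[
w(x)-\delta(\tau_0)\lesssim\sigma^{1+\kappa(\alpha-1)},\qquad\sup_{B_\rho(x)}|R_x|\lesssim\sigma^{\alpha+\kappa/2}.
\]
\item[(b)] $b_j\lesssim\sigma^{\alpha-j+\kappa/4}$ on $\R$ for every $j\in J$ with $0<j<\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=w(x)$, so that $|d|<\sigma$. Let $r=\sigma^{1-\kappa}$, so that $r^{\alpha+1/2}=\sigma^\alpha$. The section
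\[
R^\psi=\sum_{j\le\alpha-1}(j-\alpha)\Re\big(c_j(\tau_0;d)(w-d)^j\big)
\]
is an orthogonal sum of terms of degree at most $\alpha-1$. Hence $\|R^\psi\|_{r/2}\ge2^{1-\alpha}\|R^\psi\|_r$.

On the other hand, \eqref{e:decay} and Lemma \ref{l:local} give
\[
\|R^\psi\|_{r/2}\le2^{\frac14-\alpha}\|R^\psi\|_r+CL^C\sigma^\alpha .
\]
Therefore $\|R^\psi\|_r+\|R_x\|_r\lesssim\sigma^\alpha$, and
\begin{equation}\label{e:onE}
c_j(\tau_0;d)\lesssim\sigma^{\alpha-j+\kappa j}\qquad\text{for }j\le\alpha-1 .
\end{equation}
With \eqref{e:center}, the case $j=\alpha-1$ is the first estimate in (a). By \eqref{e:decay} and subharmonicity, $\sup_{B_\rho(x)}|R_x|\lesssim\sigma^\alpha(\rho/r)^{\alpha-1/4}$, which gives the second.

The derivative of $c_j(\tau_0;d)$ with respect to $d$ is $\lesssim\sigma^{\alpha-j-1}$. So (a) and \eqref{e:onE} give $b_j\lesssim\sigma^{\alpha-j+\kappa/2}$ on $T$ for $0<j<\alpha$. Now (b) follows from Corollary \ref{c:remez}.
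\end{proof}

When $\alpha\in\Z$, \eqref{e:onE} gains nothing for $j=0$, and $u$ does not decay away from the curve. The next proposition shows that the sum of these two terms is nevertheless small. We denote by $\xi^+$ the coordinate adapted to $\Gamma^+$.

\begin{propos}[Logarithmic estimate]\label{p:log}
Let $\alpha\in\Z$ and set $U=u+\Re b_0(\tau)$. Then $U\lesssim\sigma^{\alpha+\gamma_1/2}$ on $\{\sigma_1\le|\xi^+|\le\sigma^{\gamma_1}\}$.
\end{propos}

Assuming this, we complete the proof.

\subsection{Proof of Proposition \ref{p:improve}}
Fix $\tau_0$ and work in the frame at $\tau_0$. Let $x$ be the point of $\Gamma^+$ on the slice $\{\tau=\tau_0\}$, and set
\[
\ph=\Re\big(c_\alpha(\tau_0)(w-\delta(\tau_0))^\alpha\big).
\]
By Lemma \ref{l:small}(b), $b_j\rho^j\lesssim\sigma^{\alpha+\kappa'}$ for $0<j<\alpha$. Also $\rho^{\alpha+1/2}\le\sigma^{\alpha+1/4}$.

If $\alpha\notin\Z$, Lemma \ref{l:local} shows that the mean of $|R_x|$ on $B_\rho(x)$ is $\lesssim\sigma^{\alpha+\beta\kappa'}$.

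If $\alpha\in\Z$, then \eqref{e:local} gives
\begin{equation}\label{e:vU}
v-\ph-U\lesssim\sigma^{\alpha+\kappa'}\qquad\text{on }B_{2\rho}(x)\cap\{|\xi^+|\ge\sigma_1\}.
\end{equation}
By Proposition \ref{p:log}, $v-\ph\lesssim\sigma^{\alpha+\gamma_1/2}$ there. As in \eqref{e:Rout} and \eqref{e:Rin}, the mean of $|R_x|$ on $B_\rho(x)$ obeys the same bound.

In both cases, subharmonicity gives a constant $\gamma_2\in(0,\kappa']$, independent of $\gamma$, such that
\[
\sup_{B_{\rho/2}(x)}|R_x|\lesssim\sigma^{\alpha+\gamma_2}.
\]
Along the rays issuing from $x$, parametrized by the distance $t$ from $x$, we have $\big|\frac d{dt}(t^{-\alpha}|v|)\big|\le t^{-\alpha-1}|R_x|$. On $\de B_{\rho/2}(x)$ we have $|v|-|\ph|\lesssim\sigma^\alpha\le\sigma^{\gamma_2}\rho^\alpha$. Integrating inwards,
\begin{equation}\label{e:final}
|v|-|\ph|\lesssim\sigma^{\alpha+\gamma_2}+\sigma^{\gamma_2}t^\alpha\qquad\text{on }B_t(x),\quad t\le\rho/2 .
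\end{equation}

Set $\gamma=\gamma_2/(\alpha+3)$ and $\sigma^+=\sigma^{1+\gamma}$. The right hand side of \eqref{e:final} is at most $2\sigma^{3\gamma}\max\{t,\sigma^+\}^\alpha$. Moreover $(\sigma^+)^{1-\gamma}\ll\rho$. On the slice $\{\tau=\tau_0\}$ we have $\xi^+-(w-\delta)\lesssim\sigma|w-\delta|$. This proves (ii) of Definition \ref{d:approx} for $(\Gamma^+,a^+)$ and $\sigma^+$.

To prove (i), suppose that $x'\in\Sigma$ lies on this slice and has $|\xi^+|\ge\sigma^+$. Its distance $t$ from $x$ is at most $\sigma_1$, and its distance from the axis of $\ph$ is at least $t/2$. This contradicts \eqref{e:final} and Lemma \ref{l:close}, applied at scale $2t$. \qed

\section{The logarithmic estimate}\label{s:log}

This section proves Proposition \ref{p:log}. The function $U$ is an analytic function plus the potential of a source concentrated near the curve. We show that the flux of this source is smaller than $U$ by a factor $1/L$. This allows us to absorb it in Lemma \ref{l:interp}.

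We write $\xi$ for $\xi^+$ and set
\[
\rho_2=\sigma^{1-\kappa'/4},\qquad\rho_3=\sigma^{1-\kappa'/2},\qquad\rho_0=\sigma^{\gamma_1},
\]
so that $\sigma_1\ll\rho_2\ll\rho_3\ll\rho\ll\rho_0\ll\ell$. We denote by $\nn$ any quantity which is $\lesssim\sigma^{\alpha+\gamma_1}$.

Recall that $U\lesssim\sigma^\alpha$. By \eqref{e:lines}, $b_0',b_0''\lesssim\sigma^\alpha$. In the frame at $\tau_0$, the function $U$ therefore differs by $\nn$, on $B_{C\rho_0}$, from
\[
U_0=u+\Re b_0(\tau_0).
\]
In each frame we normalize $u$ like $v$, so that $U_0$ is harmonic where $|\xi|\ge\sigma_1/10$.

It suffices to prove the estimate on the slice $\{\tau=0\}$. With $\omega$ as in Section \ref{s:interp}, let
\[
W=\sup\big\{|U(\xi,\tau)|/\omega(\tau):\ \sigma_1\le|\xi|\le\rho_0,\ |\tau|\le2h_1\big\}.
\]
We will show that
\begin{equation}\label{e:goal}
W\lesssim\sigma^{\alpha+\gamma_1-2\nu}.
\end{equation}
Since $\omega(0)\le\sigma^{-2\nu}$ and $4\nu\le\gamma_1/2$, this proves the proposition. We argue by contradiction: if \eqref{e:goal} fails with large enough implicit constants, then Lemma \ref{l:interp}(a) shows that every term $\nn$ below is $o(1)W\omega$.

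\medskip
\textit{Step 1. $U$ is negligible near $E$.} Let $x\in E$, and let $\ph$ be the model of Section \ref{s:proof} for $\tau_0=\tau(x)$. Let $t$ denote the distance from $x$. By Lemma \ref{l:small}(a), $(t\de_t-\alpha)(v-\ph)=\nn$ on $B_\rho(x)\cap\{|\xi|\ge\sigma_1/2\}$.

A ray from $x$ through a point with $|\xi|\ge\sigma_1$ stays in $\{|\xi|\ge\sigma_1/2\}$ from that point on. We integrate from $t=\rho$, where $v-\ph\lesssim\sigma^\alpha$. Since $\sigma^\alpha(\rho_3/\rho)^\alpha=\nn$, \eqref{e:vU} gives
\begin{equation}\label{e:nearE}
U=\nn\qquad\text{on }B_{4\rho_3}(x)\cap\{|\xi|\ge\sigma_1\}.
\end{equation}

\medskip
\textit{Step 2. The flux.} In the frame at $0$, let $\cF=\Delta u$. It is $\lesssim\sigma^{\alpha-2}$ and is supported in $\{|\xi|\le\sigma_1/10\}$. Let $\mu(s)\lesssim\sigma^\alpha$ be the density of the push-forward of $\cF\,dx$, restricted to $\{|\tau|<h_0/4\}$, under the coordinate $\tau$. Let $\bar\mu$ be the mollification of $\mu$ at scale $\rho_2$. We claim that, for $|s|\le\frac32h_1$,
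\begin{equation}\label{e:flux}
|\bar\mu(s)|\le\frac{C_0}L\,\sup\big\{|U|:\ \sigma_1\le|\xi|\le2\rho_2,\ |\tau-s|\le C\rho_2\big\}+\nn .
\end{equation}

To see this, pass to the frame at $s$, which changes the normalizations by bounded factors. Let $p$ be the coordinate along the tangent line. On the part of the support of $\cF$ that contributes to $\bar\mu(s)$, the function $\tau-s$ is a linear function of $p$ up to $O(\sigma_1)$. Hence $\bar\mu(s)$ is a bounded multiple of $\int\cF\Psi$, up to an error $\lesssim\sigma^\alpha\sigma_1/\rho_2=\nn$. Here
\[
\Psi=\phi(p)\,\Theta(|w-\delta|),
\]
where $\phi$ is a mollifier at scale $\rho_2$, and $\Theta(r)$ equals $1$ for $r\le2\sigma_1$, vanishes for $r\ge\rho_2$ and is affine in $\log r$ in between.

Since $\int\Delta\Psi=0$, we have $\int\cF\Psi=\int U_0\,\Delta\Psi$. The measure $\Delta\Psi$ has total variation at most $C/\log(\rho_2/\sigma_1)\le C_0/L$. Its mass in $\{|w-\delta|<2\sigma_1\}$ is $O(\sigma_1^2/\rho_2^2)$. This proves \eqref{e:flux}.

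Combining \eqref{e:flux} with \eqref{e:nearE}, we obtain
\begin{equation}\label{e:flux2}
|\bar\mu|\le\frac{2C_0}LW\omega+\nn\quad\text{on }[-\tfrac32h_1,\tfrac32h_1],\qquad\bar\mu=\nn\quad\text{on }T\cap[-\tfrac32h_1,\tfrac32h_1].
\end{equation}

\medskip
\textit{Step 3. An almost holomorphic extension.} Still in the frame at $0$, write
\[
u=H-\int_{\{|\tau|<h_0/4\}}\frac{\cF(x')}{4\pi|\cdot-x'|}\,dx' .
\]
The function $H$ is harmonic and $\lesssim\sigma^\alpha$ on $B_{h_0/5}$. It extends holomorphically, with the same bound, to the complex ball of radius $h_0/20$.

Let $X(t)\in\C^3$, $|t|<h_0/2$, be the holomorphic parametrization of $\Gamma^+$ by $\tau$. Its derivative is close to a fixed real unit vector. Hence
\[
k(t,s)=\frac1{4\pi}\Big(\frac{(X(t)-X(s))\cdot(X(t)-X(s))}{(t-s)^2}\Big)^{-1/2}
\]
is bounded and holomorphic in $t$. Let $\varsigma$ be a smooth odd function, with $\varsigma=0$ on $[0,\frac12]$ and $\varsigma=1$ on $[1,\infty)$. For $|t|\le h_1$ we define
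\[
\Phi(t)=\beta_0(t)+\Big(\frac{\lambda(0)}{\lambda(t)}\Big)^\alpha\Big[H(X(t))-\int k(t,s)\,\frac{\varsigma\big((\Re t-s)/\ell\big)}{t-s}\,\bar\mu(s)\,ds\Big],
\]
where $\beta_0$ is the holomorphic extension of $\Re b_0$. Then $\Phi\lesssim1$. The only factor which is not holomorphic is $\varsigma$, so
\begin{equation}\label{e:dbar}
|\bar\de\Phi(t)|\le\frac C{\ell+|\Im t|}\ \sup_{|s-\Re t|\le\ell}|\bar\mu(s)| .
\end{equation}

For real $|\tau|\le h_1$ and $\rho_3\le|\xi|\le\rho_0$ we claim that
\begin{equation}\label{e:near}
|U(\xi,\tau)-\Phi(\tau)|\le C\int_{|s-\tau|\le\ell}\frac{|\bar\mu(s)|}{|\xi|+|s-\tau|}\,ds+\nn .
\end{equation}
Indeed, in the formula for $u$ we replace $x'$ by $X(\tau(x'))$, and then $\mu$ by $\bar\mu$. The errors are $\lesssim\sigma^\alpha\sigma_1/\rho_3$ and $\lesssim\sigma^\alpha\rho_2/\rho_3$. In $H$, and for the sources with $|s-\tau|\ge\ell/2$, we then move the point of evaluation to $X(\tau)$. This costs $\lesssim\sigma^\alpha\rho_0/\ell^2$. All three errors are $\nn$, and the remaining sources give the integral in \eqref{e:near}.

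\medskip
\textit{Step 4. The estimate at radius $\rho_0$.} Apply \eqref{e:near} at a node $t_j\in T'$, with $|\xi|=\rho_3$. There $U=\nn$ by \eqref{e:nearE}. By \eqref{e:flux2}, only points $s\notin T$ contribute to the integral, up to $\nn$. By Assumption \ref{a:main}(c), these points fill a fraction at most $C\vartheta$ of each of the $O(L)$ dyadic ranges of $|s-t_j|$. Hence
\[
|\Phi(t_j)|\le(C\vartheta+o(1))\,W\omega(t_j).
\]
By \eqref{e:flux2} and \eqref{e:dbar}, Lemma \ref{l:interp}(b) applies with $\Lambda=(C/L)W+CL^C\sigma^{\alpha+\gamma_1-2\nu}$. It gives $|\Phi|\le(C\vartheta+o(1))W\omega$ on $[-h_1/2,h_1/2]$.

Now use \eqref{e:near} with $|\xi|=\rho_0$. The integral of the kernel is at most $2\gamma_1L$. Therefore
\[
|U|\le\big(C\vartheta+C\gamma_1+o(1)\big)W\omega\qquad\text{for }|\xi|=\rho_0,\ |\tau|\le h_1/2 .
\]
The constant $C$ depends only on $\alpha$, and not on $\gamma_1$, $\vartheta$ or $q$. We now fix $\vartheta$ and $\gamma_1$ so small that
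\begin{equation}\label{e:outer}
|U|\le\tfrac13W\omega\qquad\text{for }|\xi|=\rho_0,\ |\tau|\le h_1/2 .
\end{equation}

\medskip
\textit{Step 5. The estimate at radius $\sigma_1$.} Fix $|\tau_0|\le h_1/3$. Let $A$ and $B$ be the suprema of $|U|$ over $|\tau-\tau_0|\le\ell$ on $\{|\xi|=\sigma_1\}$ and on $\{|\xi|=\rho_0\}$ respectively. Set
\[
s(\xi)=\frac{\log(|\xi|/\sigma_1)}{\log(\rho_0/\sigma_1)} .
\]
Between these two cylinders, $\cL U\lesssim\sigma^\alpha$. We compare $\pm U$ with
\[
(1-s)A+sB+CL^C\sigma^\alpha\big(\rho_0-|\xi|+\ell^{-2}(\tau-\tau_0)^2\big).
\]
This is a supersolution for suitable constants, because $\cL(-|\xi|)\le-1/(2|\xi|)$ and $|\xi|\le\rho_0\ll\ell^2$. We obtain
\begin{equation}\label{e:barrier}
|U|\le(1-s)A+sB+\nn\qquad\text{for }\sigma_1\le|\xi|\le\rho_0,\ |\tau-\tau_0|\le2\rho .
\end{equation}

Work in the frame at $\tau_0$, with $x$ and $\ph$ as in Section \ref{s:proof}, and write $Y=W\omega(\tau_0)$. Then $A\le(1+o(1))Y$, and $B\le(\frac13+o(1))Y$ by \eqref{e:outer}. Outside a subset of $B_\rho(x)$ of vanishing relative volume, $s=s_0+o(1)$, where $s_0=\kappa'/(1-\gamma_1)$. So \eqref{e:barrier} shows that the mean of $|U_0|$ on $B_\rho(x)\cap\{|\xi|\ge\sigma_1\}$ is at most $(1-\frac{s_0}2+o(1))Y$.

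The function $U_0/Y$ is harmonic and bounded by $2$ on $B_{L\rho}(x)\cap\{|\xi|\ge\sigma_1\}$. Rescale it by $\rho$ and let $\sigma\to0$. Every limit is a bounded harmonic function on the complement of a line in $\R^3$, hence a constant. Since $|\nabla U_0|\le CY/|\xi|$ for $|\xi|\ge2\sigma_1$, dominated convergence shows that the mean of $|(\cdot-x)\cdot\nabla U_0|$ on $B_\rho(x)\cap\{|\xi|\ge2\sigma_1\}$ is $o(1)Y$.

By \eqref{e:vU}, the harmonic function $v-\ph-U_0$ is $\nn$. As in \eqref{e:Rout}, it contributes $\nn$ to the mean of $|R_x|$. By \eqref{e:Rin}, so does the tube $\{|\xi|\le2\sigma_1\}$. Hence the mean of $|R_x|$ on $B_\rho(x)$ is at most $\alpha(1-\frac{s_0}2+o(1))Y$. By subharmonicity,
\[
\sup_{B_{\rho/L}(x)}|R_x|\le\alpha\big(1-\tfrac{s_0}2+o(1)\big)Y .
\]

We integrate the identity $(t\de_t-\alpha)(v-\ph)=R_x$ inwards from $t=\rho/L$, along the rays from $x$ in the slice $\{\tau=\tau_0\}$. At $|\xi|=\sigma_1$ the initial value contributes $\nn$, and the integral contributes at most $\alpha^{-1}\sup|R_x|$. With \eqref{e:vU} we conclude that
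\[
|U|\le\big(1-\tfrac{s_0}2+o(1)\big)W\omega\qquad\text{for }|\xi|=\sigma_1,\ |\tau|\le h_1/3 .
\]

\medskip
\textit{Step 6. Conclusion.} Insert the last bound and \eqref{e:outer} into \eqref{e:barrier}. This gives $|U|\le(1-\frac{s_0}2+o(1))W\omega$ for all $\sigma_1\le|\xi|\le\rho_0$ and $|\tau|\le h_1/4$. For $|\tau|\ge h_1/4$, Lemma \ref{l:interp}(a) gives $|U|/\omega\lesssim\sigma^{2\alpha+1}$, which is $o(1)W$. Taking the supremum,
\[
W\le\big(1-\tfrac{s_0}2+o(1)\big)W ,
\]
a contradiction. This proves \eqref{e:goal} and Proposition \ref{p:log}. \qed

\end{document}
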